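\documentclass[11pt]{amsart}
\usepackage{fullpage,amssymb}
\numberwithin{equation}{section}
\newtheorem{theostar}{Theorem}
\renewcommand*{\thetheostar}{\Alph{theostar}}
\newtheorem{corstar}[theostar]{Corollary}
\newtheorem*{conj}{Conjecture}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newcommand{\ZZ}{\mathbb Z}\newcommand{\QQ}{\mathbb Q}\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}\newcommand{\FF}{\mathbb F}\newcommand{\DD}{\mathbb D}
\newcommand{\g}{\mathfrak g}\newcommand{\n}{\mathfrak n}\newcommand{\X}{\mathfrak X}
\newcommand{\A}{\mathcal A}\newcommand{\F}{\mathcal F}\newcommand{\so}{\mathcal O}
\newcommand{\tors}{\mathrm{tors}}\newcommand{\Sp}{\mathrm{Sp}}\newcommand{\GL}{\mathrm{GL}}
\newcommand{\bs}{\backslash}\newcommand{\ovl}{\overline}\newcommand{\wdt}{\widetilde}

\title{Generic vanishing and homological torsion for Shimura varieties with cusps}
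\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Gamma$ be a congruence lattice of any rational rank acting on a Hermitian symmetric space, for instance $\Sp_{2g}(\ZZ)$. We show that in every degree the logarithm of the order of the torsion subgroup of $H_i(\Gamma(m^n);\ZZ)$ is bounded by a power less than one of the index. For groups of Hodge type we allow all arithmetic coefficient modules, and we give a bound which is uniform over the congruence subgroups that are principal at two given primes. Both results come from a generic vanishing theorem with integral coefficients.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Torsion in the homology of Hermitian arithmetic groups}

Let $G\subset\GL_\nu$ be a semisimple group over $\QQ$ with symmetric space $D$. Let $\Gamma\subset G(\QQ)\cap\GL_\nu(\ZZ)$ be a congruence subgroup, and $\Gamma(N)$ the kernel of its reduction modulo $N$. An \emph{arithmetic module} is a $\Gamma$-stable lattice $L$ in a rational representation of $G$. The rank of $H_i(\Gamma;L)$ can be studied through automorphic forms. Its torsion subgroup is much less understood. The expected behaviour depends on the deficiency, which is the rank of $G(\RR)$ minus that of a maximal compact subgroup. The following is due to Bergeron and Venkatesh \cite{BV} for compact quotients; see \cite{AGMY} for the general case.

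\begin{conj}
Let $\Gamma_n$ be a decreasing sequence of congruence subgroups of $\Gamma$ with trivial intersection. Then $\log|H_i(\Gamma_n;L)_\tors|/[\Gamma:\Gamma_n]$ converges. The limit is zero unless the deficiency is one and $2i+1=\dim D$.
\end{conj}

Most work on this conjecture uses analytic torsion in deficiency one. This is the case of \cite{BV}, and of Raimbault's upper bound for Bianchi groups \cite{Ra}, where the cusps are the main difficulty. That method needs a spectral gap, which excludes trivial coefficients. It also sees only an alternating product over all degrees, so it cannot prove the vanishing half of the conjecture.

Vanishing has been obtained by other means in low degrees. For $H_1$ in higher rank see Ab\'ert--Gelander--Nikolov \cite{AGN} and Slutsky \cite{Sl}. For principal congruence subgroups in degrees below the rational rank see Ab\'ert--Bergeron--Fr\k{a}czyk--Gaboriau \cite{ABFG}. For $\Sp_{2g}(\ZZ)$ this covers $i\le g-1$, whereas the virtual cohomological dimension is $g^2$.

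We deal here with all degrees. \emph{Throughout, $G$ is simply connected, none of its $\QQ$-simple factors is compact over $\RR$, and $D$ is Hermitian of complex dimension $d$.} The deficiency is then zero. We have non-compact quotients in mind, but make no assumption on the rational rank. We say that $G$ is \emph{of Hodge type} if it is the derived group of a Shimura datum of Hodge type. The Siegel, Hilbert and Picard modular groups are examples.

\begin{theostar}\label{A}
Suppose that $L=\ZZ$, or that $G$ is of Hodge type and $L$ is any arithmetic module. For every $m\ge2$ there are $C,\delta>0$ such that for all $i$ and all large $n$
\[
\log|H_i(\Gamma(m^n);L)_\tors|\le C\,[\Gamma:\Gamma(m^n)]^{1-\delta}.
\]
\end{theostar}

The next result is not restricted to towers, nor to normal subgroups.

\begin{theostar}\label{B}
Let $G$ be of Hodge type, $L$ an arithmetic module and $p\ne q$ two primes. There are $C,\delta,n_0>0$ with the following property. For every congruence subgroup $\Gamma'\subset\Gamma$ of level prime to $pq$, all $n,n'\ge n_0$ and all $i$, the group $\Lambda=\Gamma'\cap\Gamma(p^nq^{n'})$ satisfies
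\[
\log|H_i(\Lambda;L)_\tors|\le C\,(p^{-\delta n}+q^{-\delta n'})\,[\Gamma:\Lambda].
\]
\end{theostar}

In particular, for these groups the conjecture holds in all degrees and for all $L$ along every chain of principal congruence subgroups which is cofinal among congruence subgroups.

\subsection{A few words about the proof}

Fix a prime $p$. For $n$ large and $k\le n/4$, the group $\Gamma(p^n)/\Gamma(p^{n+k})$ is the Lie algebra of $G$ modulo $p^k$. Its characters $\psi_\xi$ are indexed by linear forms $\xi$ on the Lie algebra, and take values in $\ZZ[\zeta]$ where $\zeta$ is a root of unity of order $p^k$. We call $\xi$ \emph{generic} if it is regular semisimple in a quantitative sense, made precise in \ref{generic}. The proportion of non-generic characters is exponentially small in $k$.

\begin{theostar}\label{C}
Let $L$ be as in Theorem \ref{A}. There are $c,k_0$ such that for $k_0\le k\le n/4$ and generic $\xi$
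\[
p^c\cdot H_i\bigl(\Gamma(p^n);L\otimes\ZZ[\zeta](\psi_\xi)\bigr)=0\qquad\text{for all } i<d.
\]
\end{theostar}

There is no condition on $p$, and all torsion primes are covered. The non-generic characters span a subcomplex of small rank, whose torsion is bounded by Hadamard's inequality. Together with an estimate at the cusps this leads to Theorems \ref{A} and \ref{B}.

Theorem \ref{C} is proved by stationary phase on $X=\Gamma\bs D$, viewed as a $p$-adic analytic variety. On a polydisc of radius $p^{-n}$ in $X$, the local system given by $\psi_\xi$ is the Kummer sheaf of the exponential of a linear function. The slope of this function is the value of $\xi$ on the geometric Sen operator, and the sheaf is acyclic unless the slope is small. By a theorem of Rodr\'iguez Camargo \cite{RC2}, the slope is small only above the zeros of a vector field on a flag variety. For generic $\xi$ these are isolated, so the cohomology localises to an affinoid of the minimal compactification. There it vanishes above degree $d$. The polydiscs are orbits of logarithmic vector fields, which makes all estimates uniform up to the boundary.

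The statement is modelled on the generic vanishing theorem of Green and Lazarsfeld \cite{GL}. The closest result for Shimura varieties seems to be that of Lan and Pan \cite{LP}, which concerns rational completed cohomology with sufficiently regular infinitesimal character. Torsion vanishing theorems are known for regular weights and large primes \cite{LS}, and after localising at a generic maximal ideal of a Hecke algebra \cite{CS,HL,YZ}. These do not bound the size of the torsion that remains.

\subsection{Betti numbers}

The same argument gives L\"uck approximation over every field, with an error term.

\begin{corstar}\label{D}
In the setting of Theorem \ref{A}, for every field $F$ we have
\[
\dim_F H_i(\Gamma(m^n);L\otimes F)=O\bigl([\Gamma:\Gamma(m^n)]^{1-\delta}\bigr)+
\begin{cases}(-1)^d\operatorname{rk}(L)\,\chi(\Gamma(m^n))&\text{if } i=d,\\0&\text{otherwise,}\end{cases}
\]
with constants independent of $F$.
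\end{corstar}

\subsection{Some remarks}

\subsubsection{What is not proved}
We do not obtain the conjecture for all sequences. Our subgroups must be principal and deep at one or two fixed primes, so we say nothing about squarefree levels. Outside Hodge type, Lemma \ref{flow}(ii) is the only obstacle to treating nontrivial coefficients. The method gives no bound in deficiency one.

\subsubsection{Torsion at the boundary}
Invert $p$ and take a generic character. By Theorem \ref{C} and duality, $H^d$ is torsion-free and surjects onto $H^d$ of the Borel--Serre boundary, and in degrees above $d$ restriction to the boundary is bijective. So every generic torsion class of degree $d$ on the boundary lifts to characteristic zero. For the quasi-split group $\mathrm{SU}(2,2)$ this boundary contains torus bundles over Bianchi manifolds.

\subsection{Outline}
Section \ref{prelim} fixes notation and states the results we quote. Section \ref{geom} constructs an integral model and flows on it. Section \ref{discs} studies local systems on small polydiscs. Theorem \ref{C} is proved in Section \ref{van}, and the other results in Section \ref{endgame}.

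\section{Notation and preliminaries}\label{prelim}

We fix a prime $p$ and a module $L$ as in Theorem \ref{A}, and normalise $|p|=p^{-1}$. Constants may depend on $\Gamma$, $L$ and $p$.

\subsection{Congruence subgroups and their characters}

\subsubsection{Tame subgroups}\label{tame}
Put $K_n=G(\QQ_p)\cap(1+p^nM_\nu(\ZZ_p))$, $\g=\operatorname{Lie}G(\QQ_p)$ and $\g_0=\g\cap M_\nu(\ZZ_p)$. We may replace $\Gamma$ by $\Gamma(p^{n_1})$ for a large $n_1\ge4$. So we assume that $\Gamma$ is neat, acts trivially on $L/p$, and has closure $K^p\times K$ in $G(\mathbb A_f)$, where $K=K_{n_1}$.

A subgroup $\Gamma'\subset\Gamma$ is \emph{tame} if it contains $\Gamma(N)$ for some $N$ prime to $p$. When $G$ is not of Hodge type we also require $\Gamma/\Gamma(N)$ to be solvable of order prime to $p$. We write $\Gamma'(p^n)=\Gamma'\cap K_n$. By strong approximation, for $n\ge n_1$ and $k<n$ we have
\[
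\Gamma'(p^n)/\Gamma'(p^{n+k})=K_n/K_{n+k}\cong\g_0/p^k .
\]
For $\xi\in\g_0^\vee$, extended to a linear form on $M_\nu(\ZZ_p)$, we put $\psi_\xi(g)=\zeta^{\xi((g-1)/p^n)}$.

\subsubsection{Generic characters}\label{generic}
Let $h=\dim\wedge^d\g$. Using a multiple of the Killing form we identify $\xi\in\g_0^\vee$ with an element $Y_\xi\in\g_0$. Let $\Delta$ be the invariant polynomial on $\g$ which on a Cartan subalgebra equals $\prod(\chi-\chi')$, the product being over the ordered pairs of distinct weights of $\wedge^d\g$. It is nonzero and homogeneous. It takes integral values on $\g_0\otimes\so_{\CC_p}$, so it has integral coefficients. We say that $\xi$ is \emph{generic} if
\[
|\Delta(Y_\xi)|^{2h}\ge p^{-k/2}.
\]
This depends only on $\xi$ modulo $p^k$, and is invariant under $K$ and $\ZZ_p^\times$. The set where a nonzero polynomial has absolute value at most $\eta$ has Haar measure $O(\eta^{\alpha})$ for some $\alpha>0$. Hence for some $\delta_0>0$
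\begin{equation}\label{few}
\text{the proportion of non-generic $\xi$ modulo $p^k$ is } O(p^{-\delta_0k}).
\end{equation}

\subsection{Shimura varieties and the Sen operator}

There is a Shimura datum for a group $G'$ with derived group $G$, such that $(G'/G)(\QQ)$ is discrete in the finite adelic points. In the Hodge type case we take the given datum. In general, complex conjugation acts by $-1$ on the characters of the centre $Z_G$. So $Z_G$ embeds in a $\QQ$-torus $T$ which is compact over $\RR$. We take $G'=(G\times T)/Z_G$, to which the homomorphisms $\mathrm U(1)\to G^{\mathrm{ad}}_\RR$ defining $D$ lift.

Neat arithmetic subgroups of $G'$ lie in $G$. Thus $X=\Gamma\bs D$ is a connected component of a Shimura variety for $G'$, and the $\Gamma(p^n)\bs D$ are components of its tower at $p$.

Let $\ovl X$ be a smooth projective toroidal compactification with simple normal crossing boundary, and $f:\ovl X\to X^*$ the map to the minimal compactification. It is an isomorphism over $X$, and is defined by a power of $\omega=\det\Omega^1_{\ovl X}(\log)$ \cite{Mu}. We view these varieties over a large finite extension $E$ of $\QQ_p$, and take cohomology over $\CC_p$. A \emph{point} means a point with values in a complete algebraically closed extension $\mathbf C$ of $\CC_p$. We fix a generator of $\ZZ_p(1)$. Norms on $\g\otimes\mathbf C$ and $\wedge^d\g\otimes\mathbf C$ are those defined by $\g_0$.

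The tower gives a pro-Kummer-\'etale $K$-torsor $\wdt X\to\ovl X$. Its geometric Sen operator is a $K$-equivariant map of sheaves on $\wdt X$
\[
\theta:T_{\ovl X}(-\log)\otimes\widehat\so\longrightarrow\g\otimes\widehat\so .
\]
The Sen operator of a torsor is compatible with pull-back and change of group \cite[Theorem 1.0.4]{RC1}, and by construction with extension of the base field.

\begin{theo}[{\cite[Theorem 1.1.4]{RC2}}]\label{sen}
At every point $\tilde x$ of $\wdt X$ the map $\theta$ is injective. Its image $\n(\tilde x)$ is the nilradical of a parabolic subalgebra attached to the Hodge cocharacter. In particular it is the weight one space of a cocharacter whose weights on $\g$ are $-1,0,1$.
\end{theo}

\subsection{Coefficient sheaves}\label{coeff}

Let $\ell$ be a prime. If $\ell\ne p$ we put $s=1$ and $A=\A=\FF_\ell$. If $\ell=p$ we choose integers $r,s\ge1$ and put
\[
\tau=p-[p^\flat],\qquad A=W(\so_{\CC_p}^\flat)/(p^s,\tau^r),\qquad \A=\mathbb A_{\inf}/(p^s,\tau^r).
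\]
The sheaf $\A$ is defined functorially on rigid spaces over $\CC_p$. It is flat over $\ZZ/p^s$ and is an iterated extension of copies of $\so^+/p$.

For $\ell\neq p$ we call a module \emph{negligible} if it is zero. For $\ell=p$ we call it negligible if it is killed by $p^c\tau^e$, where $e$ is a constant and $c$ depends only on $r$. In particular $e$ does not depend on $r$, and neither exponent depends on $s,n,k,\xi$ or $\Gamma'$. Almost zero $A$-modules are killed by $[p^\flat]$, hence by $p^r$, so they are negligible. The notion is stable under subquotients and under a bounded number of extensions. It is therefore stable under first quadrant spectral sequences in bounded degree.

Let $\F$ be a Zariski-constructible sheaf of $\ZZ/\ell^s$-modules on a quasi-compact separated rigid space $Y$. We use the following facts, in which ``almost'' is to be omitted when $\ell\ne p$.
\begin{itemize}
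\item[(F1)] If $Y$ and $\F$ come from a proper variety and a sheaf on it, then $H^i(Y,\F\otimes\A)$ is almost isomorphic to $H^i_{\text{\'et}}(Y,\F)\otimes A$. See \cite[Theorem 3.7.2]{Hu} and \cite[Theorem 3.13]{Sc2}.
\item[(F2)] If $Y$ is affinoid then $H^i(Y,\F\otimes\A)$ is almost zero for $i>\dim Y$. See \cite{Ha} and \cite[Theorem 7.3]{BM} for $\ell\ne p$, and \cite[\S1.4]{Za} for $\ell=p$.
\item[(F3)] For a morphism $u:Y\to Y'$ of such spaces, the stalk of $R^iu_*(\F\otimes\A)$ at a geometric point $\operatorname{Spa}(\mathbf C,\mathbf C^+)$ is almost isomorphic to the cohomology of the fibre over $\mathbf C$. Indeed cohomology commutes with the limit over \'etale neighbourhoods, and is almost independent of $\mathbf C^+$. See \cite[\S2.6, \S8.2]{Hu} and the proof of \cite[Corollary 5.11]{Sc1}.
\end{itemize}
For $\ell=p$ the references treat $\FF_p$-sheaves tensored with $\so^+/p$, and the statements above follow by d\'evissage.

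\section{Geometry of the tower}\label{geom}

\subsection{An integral model}

The following is a version of the models of Scholze \cite{Sc3} and Pilloni--Stroh \cite{PS}, valid for all Shimura varieties.

\begin{prop}\label{model}
After enlarging $E$, the map $f$ extends to a morphism $f:\X\to\X^*$ of flat projective $\so_E$-models, and there is a morphism $\pi$ from the special fibre of $\X$ to the projective space of lines in $\wedge^d\g_0/p$, such that:
\begin{itemize}
\item[(i)] for each point $\tilde x$ of $\wdt X$ above $x$, the reduction of the line $\wedge^d\n(\tilde x)$ is the image under $\pi$ of the specialisation of $x$;
\item[(ii)] $f$ maps the fibre of $\pi$ over any closed point to a finite set.
\end{itemize}
\end{prop}

\begin{proof}
By Theorem \ref{sen}, $\phi=\wedge^d\theta$ is a nowhere vanishing section of $\wedge^d\g\otimes\omega\otimes\widehat\so$ on $\wdt X$. Let $x$ be a point of the Berkovich space of $\ovl X_{\CC_p}$, and trivialise $\omega$ near $x$. Lift $x$ to a point $\tilde x$ with values in the completed algebraic closure of its residue field $\mathcal H(x)$.

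The Galois conjugates of $\tilde x$ are $K$-translates of $\tilde x$, and $K$ acts trivially on $\g_0/p^4$. Hence $\|\sigma\phi(\tilde x)-\phi(\tilde x)\|\le p^{-4}\|\phi(\tilde x)\|$ for all $\sigma$ in the Galois group. By Ax's theorem \cite{Ax}, an element moved by at most $\eta$ under this group lies within $p^2\eta$ of $\mathcal H(x)$. So there is a rational section $\phi'$ of $\wedge^d\g\otimes\omega$, defined over $\ovl\QQ_p$ and regular at $x$, with
\begin{equation}\label{approx}
\|\phi-\phi'\|<p^{-1}\|\phi\|
\end{equation}
at $\tilde x$. The inequality then holds on the $K$-orbit of $\tilde x$. By continuity and compactness of $\wdt X$ it holds above an affinoid neighbourhood of $x$.

We obtain a finite cover of $\ovl X$ by affinoids $U$ with sections $\phi_U$ satisfying \eqref{approx}, all defined over $E$. By Raynaud's theory \cite[\S4]{BL}, after blowing up and normalising a projective model we get a normal model $\X$ with two properties: each $U$ is the generic fibre of a formal open subset, and the map from $U$ to projective space given by $\phi_U$ extends to this subset.

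On that subset the coordinates of $\phi_U$ generate an invertible lattice in $\omega$. On a normal model, functions bounded by one are integral. So by \eqref{approx} these lattices agree on overlaps, and the $\phi_U$ agree modulo $p$. By formal GAGA the lattices define a line bundle $\mathcal L$ on $\X$ extending $\omega$. The $\phi_U$ define sections which generate $\mathcal L$ on the special fibre. These give a map $\pi$ satisfying (i).

Thus $\mathcal L$ is semiample on both fibres of $\X$. By Witaszek's theorem \cite[Theorem 1.2]{Wi}, a line bundle with this property on a proper $\so_E$-scheme is semiample. Let $\X^*=\operatorname{Proj}\bigoplus_jH^0(\X,\mathcal L^j)$. A fibre of $\pi$ is a proper scheme on which $\mathcal L$ is trivial, so its image in $\X^*$ is finite.
\end{proof}

\subsection{Flows}

We may take the affinoids $U$ above so small that each has \'etale coordinates $z_1,\dots,z_d$ in which the boundary is $z_1\cdots z_d=0$. Some of the $z_i$ may be invertible. The vector fields $\partial_i=z_i\,\partial/\partial z_i$ commute and form a basis of $T_{\ovl X}(-\log)$ on $U$.

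Cover the formal completion of $\X$ by finitely many affine open subsets, each with generic fibre in some $U$. A \emph{chart} is the generic fibre $V$ of an affine open subset of one of these. For $b$ large, the derivations $p^{b-2}\partial_i$ preserve the integral functions of all charts.

Let $B_m$ be the closed polydisc $|w_1|,\dots,|w_d|\le p^{-m}$. The formula
\[
a^*\varphi=\exp\Bigl(p^b\sum_iw_i\partial_i\Bigr)\varphi
\]
defines a morphism $a:B_0\times V\to V$ with $a(0,x)=x$. Since $a^*z_i=z_i\exp(p^bw_i)$, the map $a_x=a(\cdot,x)$ takes values in $X$ if $x\in X$, and in the boundary otherwise.

\begin{lemma}\label{flow}
If $b$ is large there is a constant $c_1$ such that the following hold for every chart $V$, every point $x$ of $V\cap X$ and every lift $\tilde x$.
\begin{itemize}
\item[(i)] The elements $\Theta_i=\theta(p^b\partial_i)(\tilde x)$ have norm at most $p^{-2}$. Their $\so_{\mathbf C}$-span contains $p^{c_1}$ times the unit ball of $\n(\tilde x)$.
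\item[(ii)] The covering of $X$ given by any tame subgroup splits over $a_x$.
\item[(iii)] For $\ell=p$, multiplication by $p^c\tau^e$ on $a_x^*L\otimes\A$ factors through $\A^{\operatorname{rk}L}$, with $c,e$ as in \ref{coeff}.
\end{itemize}
\end{lemma}

\begin{proof}
(i) The preimage of $U$ in $\wdt X$ is compact. On it the $\|\theta(\partial_i)\|$ are bounded above, and $\|\theta(\partial_1)\wedge\dots\wedge\theta(\partial_d)\|$ is bounded below by Theorem \ref{sen}.

(ii) A polydisc has trivial Picard group, and its units have roots of every order prime to $p$. This settles the case of solvable quotients of order prime to $p$.

Let $G$ be of Hodge type. Choose a symplectic embedding with $\Gamma\subset\Sp_{2g}(\ZZ)$, and an integer $M\ge3$ prime to $p$. Let $\mathcal S_M$ be the Siegel moduli space of level $M$ over $\ZZ_p$, and $\ovl{\mathcal S}_M$ a smooth projective toroidal compactification \cite{FC}. We choose the cone decomposition for $\ovl X$ compatibly \cite[6.25]{Pi}. Then the normalisation $\ovl X'$ of $\ovl X$ in the cover of level $M$ maps to $\ovl{\mathcal S}_M$.

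The $\partial_i$ lift to $\ovl X'$, which is Kummer \'etale over $\ovl X$. Cover the preimage of each $U$ by finitely many affinoids, each specialising into an affine open subset of $\ovl{\mathcal S}_M$. For $b$ large the flow lifts to these affinoids and is the identity modulo $p$. So $a_x$ lifts to a map $\operatorname{Spec}\so_{\mathbf C}\langle w\rangle\to\ovl{\mathcal S}_M$ which is constant modulo $p$. Such a map factors through a strict henselisation of $\ovl{\mathcal S}_M$.

For a multiple $M'$ of $M$ prime to $p$, the cover $\mathcal S_{M'}\to\mathcal S_M$ is finite \'etale over $\ZZ_p$. By Abhyankar's lemma it splits over the strict henselisation after extracting roots of order prime to $p$ of the equations of the boundary. These equations pull back to units of $\mathbf C\langle w\rangle$, which have such roots. So all these covers split over $a_x$, and they dominate the tame covers.

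(iii) The local system $L\otimes\ZZ_p$ extends to a Kummer \'etale local system $\mathbb L$ on $\ovl X$. It is de Rham, associated with an integrable logarithmic connection $(\mathcal E,\nabla)$ \cite{DLLZ}. In particular $(\mathcal E\otimes\so\mathbb B^+_{\mathrm{dR},\log})^{\nabla=0}$ is a $\mathbb B^+_{\mathrm{dR}}$-lattice in $\mathbb L\otimes\mathbb B_{\mathrm{dR}}$ which depends only on $(\mathcal E,\nabla)$; see \cite[\S2.2]{RC2}.

It suffices to treat the finitely many maximal charts. For $b$ large the series $\exp(p^b\sum w_i\nabla_{\partial_i})$ converges, and identifies the connections $a^*\mathcal E$ and $\mathrm{pr}^*\mathcal E$ on $B_0\times V$. So there are maps in both directions between $a^*\mathbb L\otimes\mathbb B^+_{\mathrm{dR}}$ and $\mathrm{pr}^*\mathbb L\otimes\mathbb B^+_{\mathrm{dR}}$ whose composite is a fixed power $\tau^e$. Now $\mathbb B_{\mathrm{dR}}^+/\tau^r=(\mathbb A_{\inf}/\tau^r)[1/p]$ and $B_0\times V$ is quasi-compact. Hence modulo $\tau^r$ both maps become integral after multiplication by a power of $p$ depending only on $r$. Reduce them modulo $p^s$ and restrict to $B_0\times\{x\}$, where $\mathrm{pr}^*\mathbb L$ is constant.
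\end{proof}

We fix such a $b$ from now on.

\subsection{Critical points}

\begin{lemma}\label{crit}
Let $\xi\in\g_0^\vee$. There is a finite set $Z(\xi)$ of lines in $\wedge^d\g_0\otimes\ovl\FF_p$ with the following property. If $\n=\n(\tilde x)$ satisfies $\|\xi|_\n\|<|\Delta(Y_\xi)|^{2h}$, then the reduction of $\wedge^d\n$ lies in $Z(\xi)$.
\end{lemma}

\begin{proof}
Put $Y=Y_\xi$. We take for $Z(\xi)$ the reductions of the eigenlines of $Y$ on $\wedge^d\g\otimes\ovl\QQ_p$ that belong to simple eigenvalues.

Let $\eta=\|\xi|_\n\|$. Extend $\xi|_\n$ to a linear form of norm $\eta$ and subtract it from $\xi$. This gives an element $Y'$ of the parabolic subalgebra $\n^\perp$ with $\|Y-Y'\|\le\eta$. In particular $|\Delta(Y')|=|\Delta(Y)|$.

Let $v$ be a generator of norm one of $\wedge^d\n$, so that $Y'v=\lambda'v$ for some $\lambda'$. By Theorem \ref{sen}, $v$ spans a weight space of multiplicity one for any Cartan subalgebra of $\n^\perp$. Let $P$ and $P_1$ be the characteristic polynomials of $Y$ and $Y'$ on $\wedge^d\g$. Then $P_1'(\lambda')$ is a product of $h-1$ factors which each divide $\Delta(Y')$. So $\kappa=|P_1'(\lambda')|$ satisfies $\kappa^2>\eta$.

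The coefficients of $P-P_1$ have absolute value at most $\eta$. By Hensel's lemma, $P$ has a root $\lambda$ with $|\lambda-\lambda'|\le\eta/\kappa<\kappa$ and $|P'(\lambda)|=\kappa$. Thus $\|(Y-\lambda)v\|<\kappa$. Write $P(t)=(t-\lambda)P_2(t)$. The vector $P_2(Y)v$ lies in the eigenline of $\lambda$, and
\[
\|P_2(Y)v-P_2(\lambda)v\|<\kappa=|P_2(\lambda)|.
\]
So this eigenline has the same reduction as the line spanned by $v$.
\end{proof}

\section{Local systems on small polydiscs}\label{discs}

In this section polydiscs are over $\mathbf C$ and based at $0$, and $\pi_1$ classifies finite \'etale covers. A unit $u$ has a Kummer character $\kappa_u:\pi_1\to\ZZ_p$. For a function $\varphi$ with $\|\varphi\|\le p^{-2}$ we put $\kappa[\varphi]=\kappa_{\exp\varphi}$. Then
\begin{equation}\label{div}
\|\varphi\|\le p^{-j-2}\ \Longrightarrow\ \kappa[\varphi]\equiv0\pmod{p^j},
\end{equation}
and $\kappa[\varphi]$ is $\ZZ_p$-linear in $\varphi$. We apply this notation to matrices entry by entry.

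\subsection{Linearisation}

\begin{prop}\label{lin}
For $n$ larger than a constant depending only on $p$, the following holds. Let $\rho:\pi_1(B_0)\to1+pM_\nu(\ZZ_p)$ be a continuous homomorphism, and let $\Theta_i$ be the value at the base point of its Sen operator on $\partial/\partial w_i$. Then on $\pi_1(B_n)$
\[
\rho\equiv1+\kappa\Bigl[\sum_i\Theta_iw_i\Bigr]\pmod{p^{n+\lfloor n/4\rfloor}}.
\]
\end{prop}

We first recall how the Sen operator is computed on the circle $|T|=1$. Let $\Pi$ be the fundamental group of the circle and $R=\so_{\mathbf C}\langle T^{\pm1}\rangle$. Let $S$ be the completed integral closure of $R$ in the universal cover. There is a constant $c_0$ with the following properties.
\begin{itemize}
\item[(S1)] Let $\rho:\Pi\to1+p^jM_\nu(\ZZ_p)$ with $j\ge3c_0$. There are $g\in1+p^{j-c_0}M_\nu(S)$ and $\Phi\in p^{j-c_0}M_\nu(R)$ with $g^{-1}\rho(\sigma)\sigma(g)=\exp(\kappa_T(\sigma)\Phi)$ for all $\sigma$. The Sen operator on $T\,d/dT$ is $g\Phi g^{-1}$; this fixes our choice of sign.
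\item[(S2)] If $\varphi\in R$ and $\varphi\kappa_T$ is a coboundary with values in $S/p^j$, then $\varphi\in p^{j-c_0}R$.
\item[(S3)] For $u\in R^\times$ the cocycle $p^{c_0}(\kappa_u-(Tu'/u)\kappa_T)$ is a coboundary with values in $S$.
\end{itemize}
For (S1) see \cite[Lemma 1]{Fa} and \cite[II.14]{AGT}. Statements (S2) and (S3) are Faltings' computation of $H^1(\Pi,S)$ and its compatibility with $d\log$; see \cite[Lemma 5.5]{Sc1} and \cite[Lemma 3.24]{Sc2}. The estimates use only two inputs. One is almost purity for the tower $T^{1/p^\infty}$. The other is that, for a generator $\gamma$ of its group, $\gamma-1$ has an inverse of norm at most $p$ on the span of the non-integral powers of $T$. So $c_0$ does not depend on $\mathbf C$.

\begin{proof}[Proof of Proposition \ref{lin}]
Suppose that $\rho\equiv1$ modulo $p^j$ on $B_m$. Then $(\rho-1)/p^j$ is a homomorphism modulo $p^j$. By Kummer theory there is a matrix $u$ of units on $B_m$, each equal to $1$ at $0$, such that
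\begin{equation}\label{kum}
\rho\equiv1+p^j\kappa_u\pmod{p^{2j}}.
\end{equation}
Each entry satisfies $\|u-1\|<1$. Let $\lambda$ be the linear term of $u$. For $t\ge2$ we have on $B_{m+t}$, entry by entry,
\begin{equation}\label{log}
\|\log u\|\le p^{-t},\qquad\|\log u-\lambda\|\le p^{1-2t}.
\end{equation}
By \eqref{div} and the first inequality, $\rho\equiv1$ modulo $p^{j+j'}$ on $B_{m+j'+2}$ for any $j'\le j$. Starting from $(j,m)=(1,0)$ and doubling, we find that $\rho\equiv1$ modulo $p^j$ on $B_m$ for $m=j+2\lceil\log_2j\rceil$. From now on we take this $m$, with $j=\lfloor2n/3\rfloor$. Then $t=n-m=n/3-O(\log n)$.

To identify $\lambda$, restrict to the $i$th axis of $B_m$ and put $T=1+w_i/p^m$. This disc contains the circle $|T|=1$, which contains the base point $T=1$. Expand the identity in (S1) to first order and use \eqref{kum}. We find that $p^j\kappa_u-\Phi\kappa_T$ is a coboundary modulo $p^{2j-2c_0-1}$. By (S3) and (S2),
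\[
p^jTu'/u\equiv\Phi\equiv g\Phi g^{-1}\pmod{p^{2j-3c_0-1}}.
\]
At the base point the left side is $p^{j+m}\partial\lambda/\partial w_i$ and the right side is $p^m\Theta_i$. Together with \eqref{log} this gives, on $B_n$,
\[
\Bigl\|p^j\log u-\sum_i\Theta_iw_i\Bigr\|\le\max\bigl(p^{1-j-2t},\,p^{3c_0+1-2j-t}\bigr)\le p^{-4n/3+O(\log n)}.
\]
Since $2j\ge4n/3-2$, the result follows from \eqref{kum} and \eqref{div}.
\end{proof}

\subsection{Acyclicity}

Let $t=(t_1,\dots,t_d)$ with $|t_i|\le p^{-2}$. We denote by $\mathcal K_t$ the rank one local system of $\ZZ[\zeta]/\ell^s$-modules on the unit polydisc with character $\zeta^{\kappa[\sum t_iv_i]}$. We write $\DD$ for the closed unit disc.

\begin{lemma}\label{rot}
Let $\alpha(v)=\lambda v+\beta$ with $|\lambda-1|,|\beta|\le p^{-1/p}$. The image of $\alpha^*-1$ on $H^i(\DD,\A)$ is negligible.
\end{lemma}

\begin{proof}
For $\ell\ne p$ the cohomology of $\DD$ is $\FF_\ell$ in degree zero. Let $\ell=p$. The map $\alpha$ is the composite of two homotheties, with centres $0$ and $1$ and ratios $\lambda+\beta$ and $\lambda/(\lambda+\beta)$. So we may assume that $\beta=0$.

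The complex $R\Gamma(\DD,\A)$ is the sum of the constants and of the cohomology relative to the origin. We compute the latter on the perfectoid disc with coordinate $v^{1/p^\infty}$, which is a $\ZZ_p$-torsor away from the origin. Let $W_r=W(\so_{\mathbf C}^\flat)/\tau^r$. Let $\epsilon$ and $z$ be the Teichm\"uller lifts of our generator of $\ZZ_p(1)$ and of a system of $p$-power roots of $\lambda$. The relative cohomology is almost that of
\[
\bigoplus_{y\in\ZZ[1/p],\ y>0}\Bigl(W_r/p^s\xrightarrow{\ \epsilon^y-1\ }W_r/p^s\Bigr),
\]
and $\alpha$ acts by $z^y$ on the summand of index $y$. So it is enough to show that $\epsilon^y-1$ divides $p^c\tau(z^y-1)$ in $W_r$, with $c$ depending only on $r$.

An element of $W_r$ whose image in $\so_{\mathbf C}$ divides $p$ is a divisor of $p^r$. This applies to $\epsilon^y-1$ when $y\notin\ZZ$. Since $(\epsilon-1)/(\epsilon^{1/p}-1)$ generates the ideal $(\tau)$, it also shows that $\epsilon-1$ divides $p^r\tau$.

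For $y\in\ZZ$ the binomial formula gives $\epsilon^y-1=y(\epsilon-1)(1+x)$ with $x\in(r!)^{-1}\tau W_r$. As $x^r=0$, the element $\epsilon^y-1$ divides $p^{c'}y\tau$ for some $c'=c'(r)$. On the other hand $(z-1)^p\in(p,\tau)$. So $z^{p^{c''}}\equiv1$ modulo $p$ for some $c''=c''(r)$, and therefore $y$ divides $p^{c''}(z^y-1)$.
\end{proof}

\begin{prop}\label{acyc}
If $\max|t_i|\ge p^{1-k}$, the cohomology of $\mathcal K_t\otimes\A$ on the unit polydisc is negligible.
\end{prop}

\begin{proof}
Project along a coordinate for which $|t_i|$ is maximal. By (F3) we are reduced to $d=1$.

The map $v\mapsto\exp(tv)$ identifies $\DD$ with the disc $|T-1|\le|t|$. The sheaf $\mathcal K_t$ is associated with a faithful character $\psi$ of $\mu_{p^k}$ and the torsor $\{|T^{p^k}-1|\le|t|\}$. The component $\Sigma$ of this torsor which contains $1$ is a closed disc, and it is a Galois cover of $\DD$ with group $\mu=\mu_{p^k}\cap\Sigma$.

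Let $\zeta_p$ and $\zeta_{p^2}$ be roots of unity of orders $p$ and $p^2$. If $|T-1|\le|\zeta_{p^2}-1|$ then $|T^{p^k}-1|\le p^{1-k}$. So the radius of $\Sigma$ is at least $|\zeta_{p^2}-1|$, and $\zeta_p\in\mu$. Since $|\zeta_p-1|/|\zeta_{p^2}-1|=p^{-1/p}$, multiplication by $\zeta_p$ on $\Sigma\cong\DD$ is a map as in Lemma \ref{rot}.

Hence, after multiplication by some $p^c\tau^e$, the element $\zeta_p$ acts on $H^j(\Sigma,\A)\otimes\ZZ[\zeta](\psi)$ as the scalar $\psi(\zeta_p)$. It acts trivially on the cohomology of $\mu$ with coefficients in this module. So that cohomology is killed by $p^c\tau^e(\psi(\zeta_p)-1)$. When $\ell\ne p$ the same holds without the factor $p^c\tau^e$. As $\psi(\zeta_p)-1$ divides $p$, the Hochschild--Serre spectral sequence gives the result.
\end{proof}

\section{Generic vanishing}\label{van}

We prove the following uniform version of Theorem \ref{C}.

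\begin{theo}\label{gv}
There are $c,k_0$ such that for $k_0\le k\le n/4$, every generic $\xi$ and every tame $\Gamma'$, the group $H_i(\Gamma'(p^n);L\otimes\ZZ[\zeta](\psi_\xi))$ is killed by $p^c$ for all $i<d$.
\end{theo}

Let $\mathcal I$ be the local system on $X$ given by $\operatorname{Ind}_{\Gamma'(p^n)}^\Gamma\ZZ[\zeta](\psi_\xi)$. By Shapiro's lemma and Poincar\'e duality, the group in the theorem is $H_c^{2d-i}(X,\mathcal I\otimes L)$. Let $\F$ be the extension by zero of the \'etale sheaf $\mathcal I\otimes L/\ell^s$, either to $\ovl X$ or to $X^*$.

The $K$-conjugates of $\psi_\xi$ form a finite set of characters $\psi_{\xi'}$, and each $\xi'$ is generic. Choose one $\xi'$ for each of them, and let $Z$ be the union of the sets $Z(\xi')$ of Lemma \ref{crit}. We regard $Z$ as a finite set of closed points.

\subsection{Localisation}

\begin{lemma}\label{loc}
Let $V\subset\ovl X$ be the generic fibre of a formal open subset of $\X$ disjoint from $\pi^{-1}(Z)$. If $k_0$ is large then $H^j(V,\F\otimes\A)$ is negligible for all $j\le 2d$.
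\end{lemma}

\begin{proof}
By the Leray spectral sequence of the specialisation map we may assume that $V$ is a chart. Since $a(0,\cdot)$ is the identity, the identity of $H^j(V,\F\otimes\A)$ factors through $H^j(B_n\times V,a^*\F\otimes\A)$. Apply (F3) to the projection onto $V$. It then suffices to show that $a_x^*\F\otimes\A$ has negligible cohomology on $B_n$, uniformly over the points $x$ of $V$.

If $x$ is on the boundary this sheaf is zero, so let $x\in X$. We may discard the factor $L$. Indeed for $\ell\ne p$ the sheaf $a_x^*L/\ell$ is constant by Lemma \ref{flow}(ii), and for $\ell=p$ we use Lemma \ref{flow}(iii).

Choose a lift $\tilde x$, and let $\rho:\pi_1(B_0)\to K$ be the monodromy of $a_x^*\wdt X$. Its Sen operators at $0$ are the $\Theta_i$ of Lemma \ref{flow}(i). Put $w=p^nv$. By Proposition \ref{lin} we have on $B_n$
\[
\rho\equiv1+p^n\kappa\Bigl[\sum_i\Theta_iv_i\Bigr]\pmod{p^{n+k}}.
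\]
In particular $\rho$ takes values in $K_n$. By Lemma \ref{flow}(ii) the group $\pi_1(B_n)$ then fixes every coset in $\Gamma/\Gamma'(p^n)$. So $a_x^*\mathcal I/\ell^s$ is a direct sum of the characters $\psi_{\xi'}\circ\rho$, that is, of sheaves $\mathcal K_t$ with $t_i=\xi'(\Theta_i)$.

By Proposition \ref{model}(i), the reduction of $\wedge^d\n(\tilde x)$ is not in $Z(\xi')$. Lemma \ref{crit} and genericity give $\|\xi'|_{\n(\tilde x)}\|\ge p^{-k/2}$. By Lemma \ref{flow}(i),
\[
p^{-2}\ge\max_i|t_i|\ge p^{-c_1-k/2}\ge p^{1-k}
\]
as soon as $k\ge2c_1+2$. Proposition \ref{acyc} now applies.
\end{proof}

\subsection{Proof of Theorem \ref{gv}}

By Proposition \ref{model}(ii) the set $f(\pi^{-1}(Z))$ is finite, so it lies in an affine open subset of the projective scheme $\X^*$. The generic fibre $W\subset X^*$ of the formal completion of this subset is an affinoid of dimension $d$.

The space $\ovl X$ is covered by $f^{-1}(W)$ and by the generic fibre of the complement of $\pi^{-1}(Z)$. Lemma \ref{loc} applies to the second set and to the intersection of the two. The map $f$ is an isomorphism over $X$, and $\F$ vanishes on the boundary. So by (F3) it induces almost isomorphisms on the cohomology of $\F\otimes\A$, both over $W$ and over $X^*$. By (F2) and the Mayer--Vietoris sequence, $H^j(X^*,\F\otimes\A)$ is negligible for $j>d$. By (F1),
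\[
H^j_c(X,\mathcal I\otimes L/\ell^s)\otimes A\quad\text{is negligible for }j>d.
\]

For $\ell\ne p$ this says that $H^j_c(X,\mathcal I\otimes L/\ell)=0$. For $\ell=p$ the module is killed by $p^c\tau^e$ with $e$ independent of $r$, and we now choose $r=e+1$. Suppose that $H^j_c(X,\mathcal I\otimes L/p^s)$ has a direct summand $\ZZ/p^{s'}$. Then $p^c$ kills $\tau^e(A/p^{s'})\cong\so_{\CC_p}/p^{s'}$, so $s'\le c$.

Finally, $H=H^j_c(X,\mathcal I\otimes L)$ is a finitely generated abelian group, and $H/\ell^s$ embeds in $H^j_c(X,\mathcal I\otimes L/\ell^s)$. Thus $H/\ell=0$ for all $\ell\ne p$, and $p^c$ kills $H/p^s$ for all $s$. Hence $p^cH=0$. \qed

\section{From characters to torsion in (co)homology}\label{endgame}

In this section $\Gamma'$ is tame, $n$ is large, $\Lambda=\Gamma'(p^n)$ and $I=[\Gamma:\Lambda]$. Implied constants do not depend on $\Gamma'$ or $n$. Let $\ovl D$ be the Borel--Serre bordification of $D$ \cite{BS} and $M=\Lambda\bs\ovl D$. A fixed triangulation of $\Gamma\bs\ovl D$ gives the complex
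\[
C_*(M;L)=C_*(\ovl D)\otimes_\Gamma(\ZZ[\Gamma/\Lambda]\otimes L).
\]
Its terms are based free $\ZZ$-modules of rank $O(I)$, and its differentials have bounded operator norm. The same is true of the cochain complex.

\begin{lemma}\label{had}
Let $C_*$ be a complex of based free $\ZZ$-modules of finite rank, and $g$ an endomorphism of $C_*$ of rank at most $R$ in each degree. If $g$ and the differentials have norm at most $\beta\ge1$, then $|g\cdot H_i(C_*)_\tors|\le\beta^{2R}$.
\end{lemma}

\begin{proof}
This group lies in the image of $H_i(gC_*)_\tors$, which embeds in the torsion subgroup of $C_i/\partial gC_{i+1}$. The order of the latter divides every nonzero minor of maximal size of $\partial g$. Now apply Hadamard's inequality.
\end{proof}

\subsection{Homology of the boundary}

The next lemma uses the rebuilding idea of \cite{ABFG}.

\begin{lemma}\label{bd}
For all $j$ and all primes $\ell$ we have
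\[
\log|H^j(\partial M;L)_\tors|\ll nIp^{-n},\qquad\dim H^j(\partial M;L/\ell)\ll Ip^{-n}.
\]
\end{lemma}

\begin{proof}
By universal coefficients, and replacing $L$ by its dual, we may work with homology. The space $\partial\ovl D$ has an invariant cover by contractible faces whose nerve is the rational Tits building \cite[\S8]{BS}. So in the derived category of $\ZZ\Gamma$-modules, $C_*(\partial\ovl D)$ is a finite iterated extension of shifts of modules $\ZZ[\Gamma/\Gamma_P]$, where $P$ is a proper rational parabolic subgroup.

Let $\Gamma_N$ be the intersection of $\Gamma$ with the unipotent radical of $P$. Let $u\ne1$ be a central element of $\Gamma_N$ such that $\Gamma_N/\langle u\rangle$ is torsion-free. Both $\Gamma_P/\Gamma_N$ and $\Gamma_N/\langle u\rangle$ have finite classifying spaces, the first because $\Gamma$ is neat. So $\ZZ[\Gamma/\Gamma_P]$ is a finite iterated extension of shifts of $\ZZ[\Gamma/\langle u\rangle]$. Taking mapping cones, we find that $C_*(\partial\ovl D)$ is homotopy equivalent to a fixed finite free complex with a filtration whose graded pieces are shifts of complexes $u-1:\ZZ\Gamma\to\ZZ\Gamma$, with $u\ne1$ unipotent.

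Tensor this complex with $\ZZ[\Gamma/\Lambda]\otimes L$. The order $t$ of $u$ modulo $p^n$ satisfies $t\asymp p^n$, and it divides the length of every cycle of $u$ on $\Gamma/\Lambda$. Let $S$ consist of every $t$th point of each cycle. Collapsing the arcs between these points is a deformation retraction of the graded piece onto
\[
u^t-1:\ZZ[S]\otimes L\longrightarrow\ZZ[S]\otimes L .
\]
Since $u$ is unipotent on $L$, the maps and the homotopy in this retraction have norm $t^{O(1)}$.

The homological perturbation lemma assembles these small complexes into one which computes $H_*(\partial M;L)$. Its differential is a bounded sum of products of a bounded number of the maps above and of the original differential, because the filtration has fixed length. So it has rank $O(Ip^{-n})$ and norm $p^{O(n)}$. We conclude by Lemma \ref{had} with $g=1$.
\end{proof}

\subsection{The main estimate}

\begin{prop}\label{main}
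There is $\delta>0$ such that for all $i$ the group $T=H_i(\Lambda;L)_\tors$ satisfies
\begin{align}
\log|T\otimes\ZZ[1/p]|&\ll Ip^{-\delta n},\label{away}\\
\log|T\otimes\ZZ_p|&\ll Ip^{-\delta n}+n\sum_{j\ne d}\dim H_j(\Lambda;\FF_p).\label{at}
\end{align}
Moreover $\dim H_i(\Lambda;L/\ell)\ll Ip^{-\delta n}$ for $i\ne d$, uniformly in $\ell\ne p$.
\end{prop}

\begin{proof}
Put $k=\lfloor n/5\rfloor$, so that $k\le(n-k)/4$. The abelian $p$-group $Q=\Gamma'(p^{n-k})/\Lambda$ acts freely on $M$ and permutes the basis of $C_*(M;L)$. Let $g$ be $|Q|$ times the sum of the idempotents of its non-generic characters. This set of characters is Galois-stable, so $g$ lies in $\ZZ[Q]$ and is invariant under inversion.

On chains and on cochains, $g$ has norm at most $|Q|$, and rank $O(Ip^{-\delta_0k})$ by \eqref{few}. So Lemma \ref{had} gives
\begin{equation}\label{small}
\log|g\cdot H_\tors|\ll nIp^{-\delta_0k}
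\end{equation}
for each homology or cohomology group $H$ of $M$ with coefficients in $L$ or in its dual $L^\vee$.

Multiplication by $|Q|-g$ on $\ZZ[\zeta][Q]$ factors through the sum of the modules $\ZZ[\zeta](\psi_\xi)$ with $\xi$ generic. By Theorem \ref{gv}, applied to $L$ and to $L^\vee$,
\begin{equation}\label{kill}
p^c(|Q|-g)\text{ kills }H_i(M;L)\text{ and }H_i(M;L^\vee)\text{ for }i<d.
\end{equation}
Suppose that a subgroup $T'\subset H_\tors$ is killed by $p^c(|Q|-g)$. Then $p^c|Q|\,T'\subset g\cdot H_\tors$. The kernel of $p^c|Q|$ on $T'$ is a $p$-group, and the logarithm of its order is $O(n\dim H/pH)$. Since $\Gamma$ acts trivially on $L/p$, we have $\dim H/pH\ll\dim H_j(\Lambda;\FF_p)$, where $j$ is the degree of $H$. By \eqref{small}, if $j\ne d$ then $T'$ satisfies \eqref{away} and \eqref{at}.

For $i<d$ this applies to $T'=T$. For $i\ge d$ we have $T\cong H^j(M;L^\vee)_\tors$ with $j=i+1>d$. Consider the exact sequence
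\[
H_{2d-j}(M;L^\vee)=H^j(M,\partial M;L^\vee)\longrightarrow H^j(M;L^\vee)\longrightarrow H^j(\partial M;L^\vee).
\]
By \eqref{kill} the argument applies to the kernel $T'$ of the restriction of $T$ to the boundary. The quotient $T/T'$ is bounded by Lemma \ref{bd}.

Finally let $\ell\ne p$. For $i<d$, \eqref{kill} and universal coefficients show that the idempotent $g/|Q|$ is the identity on $H_i(M;L/\ell)$. So the dimension of this space is at most the rank of $g$, and likewise for $L^\vee$. The case $i>d$ follows from the exact sequence above with coefficients modulo $\ell$, and Lemma \ref{bd}.
\end{proof}

\subsection{Conclusion}

\subsubsection{Proof of Theorem \ref{B}}
Replace $\Gamma$ by $\Gamma((pq)^{n_1})$ with $n_1$ large, so that the assumptions of \ref{tame} hold at both primes, and intersect $\Gamma'$ with it. Then $\Gamma'\cap\Gamma(q^{n'})$ is tame for $p$, and $\Gamma'\cap\Gamma(p^n)$ is tame for $q$. Since $|T|\le|T\otimes\ZZ[1/p]|\cdot|T\otimes\ZZ[1/q]|$, it suffices to apply \eqref{away} at $p$ and at $q$. \qed

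\subsubsection{Proof of Theorem \ref{A} and Corollary \ref{D}}
Replace $\Gamma$ by $\Gamma(m^{n_1})$ with $n_1$ large. Let $p$ be a prime factor of $m$, and $N$ the prime-to-$p$ part of $m^n$. The group $\Gamma/\Gamma(N)$ is nilpotent of order prime to $p$, so $\Gamma(N)$ is tame. Thus Proposition \ref{main} applies to $\Lambda=\Gamma(m^n)$. Since $I\le m^{n\nu^2}$, the saving it gives is a positive power of $I$. If $m$ has two distinct prime factors, Theorem \ref{A} follows from \eqref{away} as before.

There remains the tower $\Gamma(p^n)$. He \cite{He} has proved, for all Shimura varieties, that the colimit over the levels at $p$ of the cohomology with coefficients in $\FF_p$ vanishes above degree $d$. Restricting to a component we get
\[
\varinjlim_nH^j(\Gamma(p^n);\FF_p)=0\qquad\text{for }j>d.
\]
In a $p$-adic analytic tower the $j$th Betti number modulo $p$ is $\beta_jI+O(Ip^{-n})$, where $\beta_j$ is the rank over $\FF_p[[K]]$ of the dual of this colimit \cite{CE,BLLS}. Hence $\dim H_j(\Gamma(p^n);\FF_p)\ll Ip^{-n}$ for $j>d$. By Poincar\'e duality and Lemma \ref{bd} the same bound holds for $j<d$. Now \eqref{away} and \eqref{at} give Theorem \ref{A}.

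For Corollary \ref{D}, let $i\ne d$ and let $\ell$ be a prime. If $m$ has a prime factor $p\ne\ell$, then $\dim H_i(\Lambda;L/\ell)$ is bounded by the last statement of Proposition \ref{main}. Otherwise it is bounded by the previous paragraph. The Betti numbers in characteristic zero are no larger. The Euler characteristic then determines the dimension in degree $d$. \qed

\end{document}
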